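\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\sub}{\operatorname{sub}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\title{Revealment of graph properties\\ and the randomized evasiveness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a randomized algorithm deciding a nontrivial monotone property
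of $n$-vertex graphs must examine at least $n^{4/3+c}$ pairs of vertices, where
$c>0$ is an absolute constant. This improves the exponent $4/3$ obtained by
Hajnal in 1991. When the critical probability of the property is at distance
$n^{-o(1)}$ from $0$ and $1$, which is the range where earlier bounds were
weakest, we obtain the conjectured exponent $2$. In that range monotonicity is not
needed: the output of an algorithm making $Q$ queries to a dense random graph
has covariance at most $n^{-1+o(1)}\sqrt Q$ with every graph property. The proof
is based on a higher order version of the revealment theorem of Schramm and
Steif, which is applied repeatedly as the random graph is gradually exposed.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $V=\{1,\dots,n\}$ and let $E$ be the set of edges of the complete graph on
$V$. A graph is a point $x\in\{0,1\}^E$, and a {\bf graph property} is a
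function $f:\{0,1\}^E\to\{0,1\}$ that is invariant under permutations of $V$.
We consider randomized algorithms which read the bits $x_e$ one at a time,
choosing each query in the light of the earlier answers. Let $R(f)$ be the
least $Q$ for which some algorithm makes at most $Q$ queries and outputs $f(x)$
with probability at least $2/3$, for every $x$. A lower bound on $R(f)$ is also,
up to a factor $3$, a lower bound on the worst case expected cost of algorithms
that never err.

Rivest and Vuillemin~\cite{RV} proved that a deterministic algorithm needs
$\Omega(n^2)$ queries for every nonconstant monotone graph property. The
randomized evasiveness conjecture, attributed to Yao~\cite{Y77} and to Karp,
asserts the same for randomized algorithms. Yao~\cite{Y91} gave the first
superlinear bound, King~\cite{Ki} proved $\Omega(n^{5/4})$, and
Hajnal~\cite{Ha} proved $\Omega(n^{4/3})$. To our knowledge, the only general
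improvement since then is the factor $(\log n)^{1/3}$ of Chakrabarti and
Khot~\cite{CK}. All of these bounds are for algorithms that never err.

More is known for properties that appear in sparse random graphs. Write $\P_p$
for the measure under which the bits are independent with mean $p$, and set
throughout
$$
q:=\min\{p,1-p\}.
$$
The {\bf critical probability} of a nonconstant monotone $f$ is the $p$ for which
$\P_p[f=1]=1/2$. The first bound below is due to Friedgut, Kahn and
Wigderson~\cite{FKW}, and the second to O'Donnell, Saks, Schramm and
Servedio~\cite{OSSS}.

\begin{theorem}[\cite{FKW,OSSS}]\label{t.old}
An algorithm that decides without error a monotone graph property with critical
probability $p$ has worst case expected cost
$\Omega(\min\{n/q,\,n^2/\log n\})$ and $\Omega(n^{4/3}q^{-1/3})$.
\end{theorem}

Thus the difficulty in passing $4/3$ lies with dense random graphs. Our main
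result is

\begin{theorem}\label{t.main}
There is a constant $c>0$ such that, for all large $n$, every nonconstant
monotone property $f$ of $n$-vertex graphs satisfies
$$
R(f)\ge n^{4/3+c}.
$$
\end{theorem}

In the dense range we get the exponent $2$. The bound holds on average,
and for properties that need not be monotone.

\begin{theorem}\label{t.dense}
For every $\epsilon>0$ there is an $a>0$ such that the following holds for all
large $n$. Let $q\ge n^{-a}$, and let $f$ be a graph property with
$1/3\le\P_p[f=1]\le2/3$. If an algorithm makes at most $Q$ queries and outputs
$f(x)$ with probability at least $9/10$ when $x$ has law $\P_p$, then
$Q\ge n^{2-\epsilon}$.
\end{theorem}

We do not prove the full conjecture. The constant $c$ in Theorem~\ref{t.main}
comes from balancing Theorem~\ref{t.dense} against the second bound in
Theorem~\ref{t.old}. It is small, and we have not computed it.

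Theorem~\ref{t.dense} follows from a sharp bound on what can be learned about
the isomorphism type of a random graph. In the next two statements $x$ has law
$\P_p$, where $p=p(n)$ satisfies
\begin{equation}\label{e.dense}
q=n^{-o(1)}.
\end{equation}
Here $n$ may run through any infinite set of integers. The bounds are uniform in
$Q\ge 1$, in the algorithm and in $f$.

\begin{theorem}\label{t.cov}
Assume~\eqref{e.dense}. Let $Z\in[-1,1]$ be the output of an algorithm making at
most $Q$ queries, and let $f:\{0,1\}^E\to\mathbb R$ be invariant under
permutations of $V$. Then
$$
|\cov(f,Z)|\le n^{-1+o(1)}\sqrt{Q\,\var f}.
$$
\end{theorem}

Apart from the $o(1)$ this cannot be improved, as one sees by taking $p=1/2$, $f$
the number of edges, and $Z$ the majority of $Q$ fixed bits.

\medskip

These results belong to the theory of revealment, introduced by Schramm and
Steif~\cite{SS} in their work on dynamical percolation. The revealment of an
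algorithm is the maximum, over the bits, of the probability that the bit is
read, where the input is random too. A balanced function of $N$ bits can have
revealment $N^{-1/2+o(1)}$, and a monotone one can have revealment
$N^{-1/3+o(1)}$; see Benjamini, Schramm and Wilson~\cite{BSW}. The second
exponent corresponds exactly to the cost $n^{4/3}$. In the examples
of~\cite{BSW} the input contains pointers. The algorithm starts at a random
place, follows the pointers, and arrives at a small structure that depends on
the input alone. No bit is likely to be read when the input is random, but once
the input is fixed some bits are read almost surely.

We show that this cannot happen in a dense random graph. The {\bf
symmetrization} of an algorithm is obtained by first relabeling $V$ by a uniform
random permutation. Define the {\bf quenched revealment} of an algorithm by
$$
\rev(x):=\max_{e\in E}\P[e\text{ is read}\mid x].
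$$

\begin{theorem}\label{t.quenched}
Assume~\eqref{e.dense} and let $c,C>0$. For all large $n$, the symmetrization of
any algorithm making at most $Q$ queries satisfies
$$
\P\bigl[\rev(x)>n^{c}\,Q/n^2\bigr]\le n^{-C}.
$$
\end{theorem}

On a heuristic level the proof runs as follows. Call an algorithm spread if, for
every fixed $j$, the chance that it finds $j$ given vertices is polynomially
small, with an exponent linear in $j$. Before the graph is exposed, a symmetrized
algorithm is spread. This remains so when we condition on the neighborhoods of
the $j$ vertices, because in a dense graph these neighborhoods split $V$ into
large classes of interchangeable vertices. We then expose the graph in a bounded
number of rounds, each of which reduces the density of hidden edges by a small
power of $n$. The information gained in one round can be represented by a
function of fairly low degree. A spread algorithm meets each Fourier set of such
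a function only a bounded number of times, and this is too few to change its
behavior. So the algorithm is still spread after the round, and in the end it is
spread given the whole graph.

The tool for one round is Theorem~\ref{t.higher}. Schramm and
Steif~\cite[Theorem 1.8]{SS} bound the part of a low degree function whose
Fourier sets are met by an algorithm at least once. We bound the part which is met
at least $r$ times, and we bound the remaining part on a rare event.

We mention some other sources of ideas. Estimating the Fourier levels of a decision tree by a
recursion of martingales, each controlling the variance of the next, is in the
spirit of Girish, Tal and Wu~\cite{GTW}. The level one case of the theorem of
Schramm and Steif was applied conditionally on an environment by Ahlberg,
Griffiths, Morris and Tassion~\cite{AGMT}, and we do the same in
Lemma~\ref{l.var}. Lemma~\ref{l.test} uses a simple form of the
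Stroock--Varopoulos inequality. The sparse case of Theorem~\ref{t.main} is the
argument of~\cite{OSSS}, which relies on an inequality of O'Donnell and
Servedio~\cite{OS}.

In Section~\ref{s.higher} we prove the higher order revealment theorem; that
section has nothing to do with graphs. Section~\ref{s.setup} sets up the
induction. Its initial step, which is the only place where symmetry and density
are used, is in Section~\ref{s.base}. Section~\ref{s.step} contains the inductive
step and the proof of Theorem~\ref{t.quenched}. Theorems~\ref{t.main},
\ref{t.dense} and~\ref{t.cov} are deduced in Section~\ref{s.lower}, and
Section~\ref{s.open} lists some questions.

\section{Higher order revealment}\label{s.higher}

\subsection{Background and statement}

Let $U$ be a finite set, and give $\Omega=\{0,1\}^U$ the product measure with
parameter $p\in(0,1)$. Set $\chi_e=(x_e-p)/\sqrt{p(1-p)}$. The functions
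$\chi_S=\prod_{e\in S}\chi_e$, $S\subseteq U$, form an orthonormal basis of
$L^2(\Omega)$, and we write $u=\sum_S\hat u(S)\chi_S$. The norm $\|\cdot\|$ is
that of $L^2(\Omega)$. For $R\subseteq U$, let $\Pi_R$ be the operator that
averages over the coordinates in $R$. It deletes the terms with
$S\cap R\ne\emptyset$.

We need algorithms that may read many bits at once. Let $\cO$ be a finite set of
{\bf operations}, where each $a\in\cO$ has a domain $D_a\subseteq U$. The
algorithm performs distinct operations $a_1,a_2,\dots$, and the operation $a_i$
reads the bits in
$$
R_i:=D_{a_i}\setminus(R_1\cup\dots\cup R_{i-1}).
$$
Let $\cF_i$ be generated by the internal randomness of the algorithm and the
answers to the first $i$ operations. The decision to stop after $i$ operations,
and otherwise the choice of $a_{i+1}$, is $\cF_i$-measurable. After the algorithm stops we put
$R_i=\emptyset$. Let $J\subseteq\cO$ be the set of operations performed, and let
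$\cF$ be the $\sigma$-field of the whole run.

Since no bit is read twice, the law of the run does not change if we give each
operation $a$ its own independent array $\xi_a\in\{0,1\}^{D_a}$ of Bernoulli($p$)
bits and let $a$ take its answers from $\xi_a$. We use this representation. The
input $x$ then consists of the answers received, completed by independent bits.
For $F\subseteq\cO$ and $A\in\cF$ set
$$
\delta_A(F):=\P\bigl[A\cap\{F\subseteq J\}\bigm|(\xi_a)_{a\in F}\bigr],
\qquad
\delta(F):=\P\bigl[F\subseteq J\bigm|(\xi_a)_{a\in F}\bigr].
$$
Finally, put $\Delta_a=1-\Pi_{D_a}$ and $\Delta_F=\prod_{a\in F}\Delta_a$. Then
$\|\Delta_Fu\|^2$ is the sum of $\hat u(S)^2$ over those $S$ that meet $D_a$ for
every $a\in F$.

\begin{theorem}\label{t.higher}
For every integer $r\ge1$ there is a $C=C(r)$ such that the following holds for
$n\ge C$. Let $|U|,|\cO|\le n^2$, $1\le k\le n^2$, $\kappa\ge e^{-\log^2n}$ and
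$A\in\cF$. Let $b(F),d(F)\ge0$ be numbers with
$$
\P[\delta_A(F)>b(F)]\le\kappa,\qquad \P[\delta(F)>d(F)]\le\kappa
\qquad\text{for }|F|\le r.
$$
If $u:\Omega\to[-1,1]$ satisfies $\sum_{|S|>k}\hat u(S)^2\le\kappa$, then
\begin{multline*}
\E\bigl[1_A\,u(x)^2\bigr]\\
\le(\log n)^C\Bigl(\sum_{|F|<r}b(F)\,\|\Delta_Fu\|^2
+k^2\sum_{|F|=r}d(F)\,\|\Delta_Fu\|^2\Bigr)+n^C\kappa .
\end{multline*}
\end{theorem}

One should think of $u^2$ as a change of the law of the input. The first sum
accounts for runs that notice the change fewer than $r$ times, and it retains
the smallness of $A$. The second sum does not involve $A$. In our application it
is smaller than any given power of $n$ once $r$ is large.

\subsection{Proof of Theorem~\ref{t.higher}}

We need a martingale estimate that remains useful on rare events.

\begin{lemma}\label{l.mart}
Let $M=\sum_{i\le n^2}\zeta_i$ be a sum of martingale differences with
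$|\zeta_i|\le n^{L}$, where $L\ge 1$. Let $\Theta$ be the sum of the $\zeta_i^2$ and of their
conditional expectations given the past. For $n$ large in terms of $L$, and
every event $A$,
$$
\E[1_AM^2]\le(\log n)^5\,\E[1_A\Theta]+n^{2L+5}e^{-\log^2n}.
$$
\end{lemma}

\begin{proof}
Freedman's inequality~\cite{Fr} says that a martingale started at $0$, with
increments bounded by $b$ and with sum of conditional variances at most $w$, ends
outside $(-z,z)$ with probability at most $2\exp(-z^2/(2w+2bz/3))$.

Fix $w>0$. Replace $\zeta_i$ by $\zeta_i1_{\zeta_i^2\le w}$ minus its conditional
mean, and stop before the sum of the conditional variances of the $\zeta_i$
exceeds $w$. The new martingale has increments at most $2\sqrt w$. On the event
$\Theta\le w$ it differs from $M$ only by the subtracted means, whose absolute
values add up to at most $\Theta/\sqrt w\le\sqrt w$. Hence
$$
\P\bigl[\Theta\le w,\ |M|>(1+2\log^2n)\sqrt w\,\bigr]\le2e^{-\log^2n}.
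$$
Take a union over the $O(\log^2n)$ powers of two between $e^{-\log^2n}$ and
$4n^{2L+2}$. Outside this union,
$M^2\le2(1+2\log^2n)^2(\Theta+e^{-\log^2n})$. On it, use $M^2\le n^{2L+4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.higher}]
Below, $C$ denotes constants that depend only on $r$. For a function $g$ on
$\Omega$, let $g^{i,j}$ be the sum of $\hat g(S)\chi_S$ over the sets $S$ that
meet exactly $j$ of $R_1,\dots,R_i$, with the answers substituted for the
coordinates in $R_1\cup\dots\cup R_i$. This is an $\cF_i$-measurable random
function on $\Omega$. Let $\sub_i$ denote substitution of the answers on $R_i$.
For $j\ge1$ we have $g^{i,j}=\Pi_{R_i}g^{i-1,j}+\zeta_i$, where
$$
\zeta_i:=\sub_i(1-\Pi_{R_i})\,g^{i-1,j-1}
=\sub_i(1-\Pi_{R_i})\,(\Delta_{a_i}g)^{i-1,j-1}.
$$
The second equality holds because a set that meets $R_i$ meets $D_{a_i}$.
The random function $\zeta_i$ has mean zero given $\cF_{i-1}$, and it does not
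depend on the coordinates in $R_1\cup\dots\cup R_i$. Therefore
\begin{equation}\label{e.rep}
g^{s,0}=\Pi_{R_1\cup\dots\cup R_s}\,g,\qquad
g^{s,j}=\Pi_{R_1\cup\dots\cup R_s}\sum_{i\le s}\zeta_i\quad(j\ge1).
\end{equation}
By induction on $j$, using the orthogonality of the $\zeta_i$ for the second bound,
\begin{equation}\label{e.crude}
\|g^{s,j}\|_\infty\le(2n^2)^j\|g\|_\infty,\qquad
\E\|g^{s,j}\|^2\le n^{2j}\|g\|^2 .
\end{equation}

\medskip\noindent{\bf Sets that are met a bounded number of times.}
Let $\tau(F)$ be the number of operations performed before the first one that
belongs to $F$, or the total number of operations if there is none. Call a
random point $y\in\Omega$ {\bf $F$-admissible} if each coordinate $y_e$ is either
a fresh Bernoulli($p$) bit or equals $\xi_a(e)$ for a specified $a\in F$ with
$e\in D_a$. Such a point has the same law as $x$. Define
$$
\Gamma_A(F,j):=\max_y\E\Bigl[1_{A\cap\{F\subseteq J\}}\,
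(\Delta_Fu)^{\tau(F),j}(y)^2\Bigr],
$$
where the maximum is over $F$-admissible $y$.

Fix $F$ and $y$, and write $g=\Delta_Fu$ and $\tau=\tau(F)$. If
$e\in R_1\cup\dots\cup R_\tau$, then $e$ has been read by an operation outside $F$,
so the run never consults the bit $y_e$. Given $\cF$ and the other
coordinates of $y$, these bits are still independent Bernoulli($p$). By Jensen's
inequality, dropping the operator $\Pi$ from~\eqref{e.rep} can only
increase the expectation in the definition of $\Gamma_A(F,j)$. For $j=0$ this gives
\begin{equation}\label{e.g0}
\Gamma_A(F,0)\le\max_y\E\bigl[\delta_A(F)\,g(y)^2\bigr]
\le b(F)\,\|\Delta_Fu\|^2+4^{|F|}\kappa .
\end{equation}

Now let $j\ge1$ and $|F|+j\le r$. For $i\le\tau$ the operation $a_i$ is not in $F$, so
$\sum_{i\le\tau}\zeta_i(y)$ is a sum of martingale differences for the
filtration generated by $\cF_i$ and $y$. Let $y^a$ and $\tilde y^a$ be obtained
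from $y$ by replacing the coordinates in $D_a$ by $\xi_a$ and by fresh bits,
respectively. Both points are $(F\cup\{a\})$-admissible. Suppose that $i\le\tau$
and $a_i=a$. Then $a\in J$ and $\tau(F\cup\{a\})=i-1$. With
$\phi=(\Delta_ag)^{i-1,j-1}$ we have
$$
\zeta_i(y)=\phi(y^a)-\tilde\E\,\phi(\tilde y^a),
$$
where $\tilde\E$ averages over the new fresh bits. So $\zeta_i(y)^2$ plus its
conditional expectation is at most
$2\phi(y^a)^2+3\tilde\E\,\phi(\tilde y^a)^2$. Lemma~\ref{l.mart}
and~\eqref{e.crude} yield
$$
\Gamma_A(F,j)\le5(\log n)^5\sum_{a\notin F}\Gamma_A(F\cup\{a\},j-1)+n^C\kappa .
$$
Iterating and using~\eqref{e.g0}, we obtain for $|F_0|+j\le r$
\begin{equation}\label{e.gj}
\Gamma_A(F_0,j)\le(\log n)^C
\sum_{F\supseteq F_0,\ |F|=|F_0|+j}b(F)\,\|\Delta_Fu\|^2+n^C\kappa .
\end{equation}
When $A$ is replaced by the certain event we write $\Gamma$ for $\Gamma_A$, and~\eqref{e.gj} holds with $d$ in
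place of $b$.

\medskip\noindent{\bf Sets that are met at least $r$ times.}
Let $H_i=\sum_{j\ge r}u^{i,j}$. Then $H_0=0$ and
$$
H_i=\sub_i(H_{i-1}+L_i),\qquad L_i:=(1-\Pi_{R_i})\,u^{i-1,r-1}.
$$
The new term $L_i$ need not be orthogonal to $H_{i-1}$. However, it interacts only
with terms whose degree is about to drop, and we let this drop pay for the
interaction. Define $\cN\chi_S=(|S|+1)\chi_S$ and
$\mathcal E(\phi)=\langle\phi,\cN\phi\rangle$. Put $\phi=H_{i-1}+L_i$ and
$\psi=(1-\Pi_{R_i})\phi$. Then
$$
\E[\mathcal E(H_i)\mid\cF_{i-1}]=\sum_S(|S\setminus R_i|+1)\,\hat\phi(S)^2
\le\mathcal E(\phi)-\|\psi\|^2 .
$$
Since $\Pi_{R_i}\cN L_i=0$, we also have
$$
\mathcal E(\phi)=\mathcal E(H_{i-1})+2\langle\psi,\cN L_i\rangle-\mathcal E(L_i)
\le\mathcal E(H_{i-1})+\|\psi\|^2+\|\cN L_i\|^2 .
$$
Consequently, at the final time $T=n^2$,
$$
\E\|H_T\|^2\le\E\,\mathcal E(H_T)\le\sum_i\E\|\cN L_i\|^2 .
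$$
The part of $L_i$ of degree above $k$ depends only on the part of $u$ of degree above
$k$, so by~\eqref{e.crude} its total contribution is at most $n^C\kappa$. Moreover,
$\|L_i\|\le\|(\Delta_{a_i}u)^{i-1,r-1}\|$. A point consisting of fresh bits is
admissible, and hence
\begin{equation}\label{e.high}
\E\|H_T\|^2\le(k+1)^2\sum_{a\in\cO}\Gamma(\{a\},r-1)+n^C\kappa .
\end{equation}

Finally, conditioning on $\cF$ gives
$$
\E[1_Au(x)^2]=\E\Bigl[1_A\Bigl\|\sum_{j<r}u^{T,j}+H_T\Bigr\|^2\Bigr]
\le(r+1)\Bigl(\sum_{j<r}\Gamma_A(\emptyset,j)+\E\|H_T\|^2\Bigr).
$$
The theorem follows from~\eqref{e.gj} and~\eqref{e.high}.
\end{proof}

\subsection{Partial exposure and functions of low degree}

The next lemma supplies the functions $u$ to which Theorem~\ref{t.higher} will be
applied. Let $U_s$ be a random subset of $U$, independent of $x$, that contains
each element independently with probability $s$.

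\begin{lemma}\label{l.test}
Fix integers $m,L\ge1$ and let $n$ be large. Let $h:\Omega\to[0,1]$, $K\ge1$ and
$\theta\ge n^{-L}$, and suppose that
$\E[(\Pi_{U_{1/K}}h)^{2m}]\ge\theta^{2m}$. Then there is a function
$u:\Omega\to[0,1]$ with
$$
\sum_{|S|>K\log^4n}\hat u(S)^2\le e^{-\log^2n}
\qquad\text{and}\qquad
\E[hu^2]\ge\frac\theta8\bigl(\|u\|^2+\theta^{2m}\bigr).
$$
\end{lemma}

\begin{proof}
Let $G(s)=\E[(\Pi_{U_s}h)^{2m}]$. Then
\begin{equation}\label{e.russo}
-G'(s)=\sum_{e\in U}\E\bigl[(\Pi_{U_s\setminus\{e\}}h)^{2m}
-(\Pi_{U_s\cup\{e\}}h)^{2m}\bigr],
\end{equation}
and by Jensen's inequality each summand is nonnegative, even conditionally on
$U_s$. Since $G(0)\le1$, there is an $s\le1/K$ with
$-G'(s)\le2mLK(\log n)\,G(s)$. Fix this $s$ and write $G=G(s)\ge\theta^{2m}$,
$Y=\Pi_{U_s}h$ and $\phi=Y^m$.

The function $\phi$ does not depend on the coordinates in $U_s$. Its variance in
any other coordinate $e$ is at most $\Pi_{\{e\}}(Y^{2m})-(\Pi_{\{e\}}Y)^{2m}$.
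So~\eqref{e.russo} gives $\E\sum_S|S|\hat\phi(S)^2\le-G'(s)$. Let
$z=1/(K\log^2n)$ and
$$
u=\sum_Se^{-z|S|}\hat\phi(S)\chi_S .
$$
This is the average of $\phi$ over a random resampling of coordinates, so
$0\le u\le1$. The required bound on the Fourier tail is clear. Since
$(1-e^{-t})^2\le t$, we have $\E\|\phi-u\|^2\le-zG'(s)=o(G)$. Also
$\E[\phi^21_{Y<\theta/2}]\le G/4$. It follows that
$\E[u^21_{Y\ge\theta/2}]\ge G/2$ for large $n$. As $u$ does not depend on the
coordinates in $U_s$,
$$
\E[hu^2]=\E[Yu^2]\ge\theta G/4\ge\frac\theta8\bigl(\E\|u\|^2+\theta^{2m}\bigr).
$$
These expectations include the average over $U_s$, so some value of $U_s$ gives
the desired function.
\end{proof}

\section{Graph algorithms and notations}\label{s.setup}

From now until the end of Section~\ref{s.step} we assume~\eqref{e.dense}. An
event holds {\bf with overwhelming probability} if, for every $C$, it fails with
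probability at most $n^{-C}$ for large $n$. We write $X\prec\beta$ if, for every
$c>0$, $X\le n^c\beta$ with overwhelming probability. All such statements are
uniform in $Q$ and in the algorithm.

Fix $\gamma\in(0,1/2)$, set
$$
\rho=n^{-\gamma},\qquad\delta_0=Q/n^2,
$$
and assume that $\delta_0\le\rho^2$. We convert an algorithm making at most $Q$
queries into one with operations $\cO=E\cup V$. The operation $e\in E$ reads the
edge $e$. The operation $v\in V$ reads all the unread edges at $v$. Follow the
given algorithm, answering from memory when it asks for an edge that has been read, and
otherwise performing the edge operation. As soon as a vertex $v$ has been an
endpoint of $\lceil\rho n\rceil$ edge operations, perform the operation $v$.
Then symmetrize the whole procedure. Whatever the answers are, the set $J$ of
operations performed satisfies
\begin{equation}\label{e.counts}
|J\cap E|\le\delta_0n^2,\qquad
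|J\cap V|\le2\delta_0n/\rho\le2\rho n,\qquad
|\{e\in J\cap E:v\in e\}|\le2\rho n
\end{equation}
for every $v$. In particular, at most $4\rho n$ edges at $v$ are read by
operations other than $v$. For $F\subseteq\cO$, let $V(F)$ consist of the
vertices in $F$ and the endpoints of the edges in $F$.

Theorem~\ref{t.higher} conditions on the arrays of a few operations. The following
definition is designed to accommodate this. Give each edge $e$, in addition to
$x_e$, a spare Bernoulli($p$) bit $x'_e$ and a label $\lambda_e$ that is uniform
in $[0,1]$, all independent.

\begin{definition}
A {\bf marking} $\cM$ consists of
\begin{enumerate}
\item[(i)] a set $W_0\subseteq V$ and a set $F\subseteq\cO$, for which we write
$W=W_0\cup V(F)$;
\item[(ii)] a set $B\subseteq W_0\cup(F\cap V)$ and a number $s_v\in[0,1]$ for
each $v\in B$;
\item[(iii)] a value $\sigma_e\in\{0,1\}$ for each edge inside $W$, that is,
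with both endpoints in $W$.
\end{enumerate}
In the {\bf $\cM$-run} of the procedure, an edge $e$ inside $W$ is answered by
$\sigma_e$. An edge $e=vz$ with $v\in B$, $z\notin W$ and $\lambda_e\le s_v$ is
answered by $x'_e$ if it is read by an operation other than $v$. In all other
cases the answer is $x_e$.
\end{definition}

Let $\cG_t(\cM)$ be generated by all the labels, the bits $x_e$ with
$\lambda_e>t$, and the bits $x_e$ of the edges that touch $B$. For the $\cM$-run set
$$
Y_t(\cM):=\P[F\subseteq J\mid\cG_t(\cM)].
$$
Also set
$$
\beta(\cM):=
\begin{cases}
\delta_0\,\rho^{|W|-2}&\text{if }W_0=\emptyset\text{ and }F\ne\emptyset,\\
\rho^{|W\setminus W_0|}&\text{otherwise.}
\end{cases}
$$
We say that the procedure is {\bf spread at $t=t(n)$} if, for each fixed $j$,
\begin{equation}\label{e.spread}
Y_t(\cM)\prec\beta(\cM)\qquad\text{uniformly over markings with }|W|\le j.
\end{equation}

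\section{Before the graph is exposed}\label{s.base}

\begin{proposition}\label{p.base}
The procedure is spread at $t=1$.
\end{proposition}

Fix a marking with $|W|\le j$ and an ordering $f_1,\dots,f_l$ of $F$. Let $A$ be
the event that these operations are all performed, in this order, and let
$X(\cM)=\P[A\mid\cG_1(\cM)]$. The number of orderings is bounded, so it is enough
to show that $X(\cM)\prec\beta(\cM)$.

Define the {\bf type} of a vertex $z\notin W$ to be
$(x_{vz},1_{\lambda_{vz}\le s_v})_{v\in B}$. Given $\cG_1(\cM)$, the law of the run
depends only on the types. Because the procedure is symmetrized, applying a
permutation of $V\setminus W$ to the types has the effect of applying it to the law of the run.

We first show that conditioning on the neighborhood of a vertex does not
help the algorithm to find that vertex.

\begin{lemma}\label{l.uncond}
Suppose that $f_l=v\in B$, and let $\cM^\circ$ be $\cM$ with $B$ replaced by
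$B\setminus\{v\}$. For all $c,C>0$, with overwhelming probability
$X(\cM)\le n^cX(\cM^\circ)+n^{-C}$.
\end{lemma}

\begin{proof}
Let $\cG=\cG_1(\cM^\circ)$. Given $\cG$, the bits $x_{vz}$ and $x'_{vz}$,
$z\notin W$, are independent Bernoulli($p$). So the two runs have the same
conditional law, and we may work with the $\cM$-run throughout.

Partition $V\setminus W$ into classes according to the type with its coordinate
$x_{vz}$ omitted. There are at most $4^j$ classes, and they are $\cG$-measurable. Let $\Sigma$
list the sums of $x_{vz}$ over the classes. By symmetry,
$X(\cM)=\P[A\mid\cG,\Sigma]$. Let $\mathcal T$ be the record of the run, including
the internal randomness, up to the moment at which the operation $v$ is chosen, or
up to the end if it is never chosen. This record determines $A$. Let $\Lambda$ be the probability of the
realized value of $\Sigma$ given $(\cG,\mathcal T)$, divided by its probability
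given $\cG$. By Bayes' rule,
$$
X(\cM)\le n^c\,\P[A\mid\cG]+\P[\Lambda>n^c\mid\cG,\Sigma].
$$
By Markov's inequality it now suffices to prove that $\Lambda\prec1$.

The ratio $\Lambda$ is a product over the classes. Consider a class of size $s$
in which the bits $x_{vz}$ sum to $\ell$. Suppose that $s'$ of these bits have been
consulted in $\mathcal T$, and that they sum to $\ell'$. The corresponding factor is
\begin{equation}\label{e.ratio}
\frac{\P[\operatorname{Bin}(s-s',p)=\ell-\ell']}{\P[\operatorname{Bin}(s,p)=\ell]}\le q^{-s'}.
\end{equation}
Let $\mu/n$ be the unconditional probability that a given vertex belongs to this class.
Given $\mathcal T$ alone, the triples $(x_e,x'_e,\lambda_e)$ are independent, and each
has density at most $1/q$ with respect to its unconditional law. Indeed,
$\mathcal T$ imposes on each triple at most one condition, of probability $p$ or
$1-p$. At most $4\rho n$ edges at $v$ are read in $\mathcal T$. Hence $s'$ is stochastically
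dominated by a binomial variable with mean at most $4\rho q^{-j}\mu=n^{o(1)}\rho\mu$.

If $\mu\le\rho^{-1/2}$, then $\P[s'\ge L]\le(n^{o(1)}\rho^{1/2})^L$ for every
fixed $L$. By~\eqref{e.dense}, this gives $q^{-s'}\prec1$.

If $\mu>\rho^{-1/2}$, then $q\rho^{1/4}\mu$ is at least a positive power of $n$.
Given $\cG$, the successively consulted bits of the class are independent
Bernoulli($p$). So Bernstein's inequality shows that with overwhelming probability
\begin{gather*}
s\ge\mu/2,\qquad s'\le\rho^{1/4}\mu,\\
|\ell-ps|\le\sqrt{qs}\,\log n,\qquad
|\ell'-ps'|\le\sqrt{q\rho^{1/4}\mu}\,\log n .
\end{gather*}
The standardized deviations in the numerator and the denominator
of~\eqref{e.ratio} are then $O(\log n)$, and they differ by $O(\rho^{1/8}\log n)$. The
two variances are polynomially large, and their ratio tends to $1$. By the
de Moivre--Laplace local limit theorem, the factor is $1+o(1)$.
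\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.base}]
We use induction on $l$, the case $l=0$ being trivial. By Lemma~\ref{l.uncond} we
may assume that $f_l\notin B$. Let $\cM^-$ be obtained by deleting $f_l$ from $F$
and restricting $\sigma$ to the resulting set $W^-$. Then $N=W\setminus W^-$ has
at most two elements.

Let $\mathcal H$ be the event that for all $v\in B$ and $z\in N$ we have
$x_{vz}=\sigma_{vz}$, and $1_{\lambda_{vz}\le s_v}$ takes its more likely value
(either one in case of a tie). This event has probability $n^{-o(1)}$. It is
independent of $X(\cM)$, because it concerns only edges inside $W$. It therefore
suffices to bound $X(\cM)$ on $\mathcal H$.

Let $X'$ be the probability of $A$ in the $\cM^-$-run given $\cG_1(\cM^-)$. The
two runs coincide if $x_e=x'_e=\sigma_e$ for all edges that are inside $W$ but not
inside $W^-$. On $\mathcal H$ this has conditional probability $n^{-o(1)}$, and it is
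conditionally independent of the $\cM$-run. Thus $X(\cM)\le n^{o(1)}X'$ on
$\mathcal H$.

Let $O$ be the orbit of $f_l$ under the permutations that fix $W^-$ pointwise and
preserve the types for $\cM^-$. By symmetry, $X'$ is unchanged when $f_l$ is
replaced by any element of $O$. Averaging over $O$ gives
$$
X'\le X(\cM^-)\,\frac{\max|J\cap O|}{|O|},
$$
where the maximum is over all runs. On $\mathcal H$ the vertices of $N$ have types of
probability at least $(q/2)^j$. With overwhelming probability every such type is
shared by $n^{1-o(1)}$ vertices, and then $|O|\ge n^{|N|-o(1)}$. The orbit $O$ is a
single operation if $N=\emptyset$. It is a set of vertices, or a set of edges with a
common endpoint, if $|N|=1$. It is a set of edges if $|N|=2$. In each
case~\eqref{e.counts} gives $|J\cap O|\le(2\rho n)^{|N|}$, so the fraction above is at
most $n^{o(1)}\rho^{|N|}$. When $W^-=\emptyset$, the orbit is $V$ or $E$,
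and~\eqref{e.counts} gives the better bound $O(\delta_0\rho^{|N|-2})$. Thus the
fraction is always at most $n^{o(1)}\beta(\cM)/\beta(\cM^-)$, which completes the
induction.
\end{proof}

\section{Exposing the graph}\label{s.step}

\begin{proposition}\label{p.step}
Let $K=\rho^{-1/2}$ and $0<t\le1$. If the procedure is spread at $t$, then it is spread at
$t/K$.
\end{proposition}

\begin{proof}
Fix $j$ and a marking $\cM$ with $|W|\le j$. We may assume that $F\ne\emptyset$. Write
$\beta=\beta(\cM)$ and note that $\beta\ge n^{-j-2}$. Let $U$ be the set of edges
with $\lambda_e\le t$ that neither touch $B$ nor lie inside $W$. Let $\cG$ be
generated by the set $U$ and by $(x_e,\lambda_e)$ for $e\notin U$.

Given $\cG$, the $\cM$-run is an algorithm on $\{0,1\}^U$ of the kind considered in
Section~\ref{s.higher}. Its internal randomness includes the spare bits, and the
domains of its operations are intersected with $U$. Let
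$$
A=\{F\subseteq J\},\qquad h=\P\bigl[A\bigm|\cG,(x_e)_{e\in U}\bigr].
$$
Given $\cG$, the edges of $U$ with label at most $t/K$ form a random subset $U_{1/K}$ as in
Lemma~\ref{l.test}, and
\begin{equation}\label{e.Yh}
Y_{t/K}(\cM)=\Pi_{U_{1/K}}h .
\end{equation}
Choose $r$, depending only on $j$ and $\gamma$, so large that
\begin{equation}\label{e.r}
\rho^{(\sqrt r-j)/2-1}\le n^{-j-2}.
\end{equation}

\medskip\noindent{\bf The hypotheses of Theorem~\ref{t.higher}.}
For $F'\subseteq\cO$ put $\nu(F')=|V(F')\setminus W|$. We claim that, uniformly over
$|F'|\le r$,
\begin{equation}\label{e.claim}
\delta_A(F')\prec\beta\rho^{\nu(F')},\qquad\delta(F')\prec\rho^{\nu(F')},
\end{equation}
where the left sides are regarded as functions of $\cG$ and of the arrays.

Let $W'=W\cup V(F')$ and $B'=B\cup(F'\cap V)$, and set $s_v=t$ for
$v\in B'\setminus B$. In any run, the answers given inside $W'$ agree with one of a bounded
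number of prescriptions $\sigma'$. So it suffices to prove~\eqref{e.claim} for the run in
which these answers are replaced by a fixed $\sigma'$. Consider an edge $vz\in U$
with $v\in B'\setminus B$ and $z\notin W'$. It is answered from the conditioned
array $\xi_v$ if it is read by the operation $v$, and by an unconditioned bit
otherwise. Every other edge of $U$ that is not inside $W'$ is answered by an
unconditioned bit. If we identify $\xi_v(vz)$ with $x_{vz}$, this is precisely the
run of a marking with data $W',B',(s_v),\sigma'$, conditioned on its
$\sigma$-field $\cG_t$. For the first bound in~\eqref{e.claim}, apply~\eqref{e.spread} to
this marking with the pair $(W_0,F\cup F')$ in item (i). For the second, use the pair
$(W,F')$.

\medskip\noindent{\bf Counting.}
Let $k=K\log^4n$ and $|S|\le k$. If $S$ meets the domain of every operation in
$F'$, then $V(F')\subseteq V(S)$, and $V(S)$ has at most $2k$ elements. So the number of such
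$F'$ with $|F'|\le r$ and $\nu(F')=i$ is $O((2k)^i)$. Moreover, $i\le2r$, and
$(i+j)^2\ge|F'|$. Since $2k\rho=n^{o(1)}\rho^{1/2}$, the sum of $\rho^{\nu(F')}$ over
these $F'$ is $O(1)$. The sum over those with $|F'|=r$ is at most
$n^{o(1)}\rho^{(\sqrt r-j)/2}$, which by~\eqref{e.r} is at most $n^{o(1)}\beta/k^2$.

\medskip\noindent{\bf Conclusion.}
Fix $c\in(0,1)$ and an integer $m\ge1$. Let $\theta=n^{2c}\beta$ and $\kappa=n^{-M}$, where the
constant $M$ is chosen below. By~\eqref{e.claim}, Markov's inequality and a union bound,
with overwhelming probability $\cG$ is such that the hypotheses of
Theorem~\ref{t.higher} hold with
$$
b(F')=n^c\beta\rho^{\nu(F')},\qquad d(F')=n^c\rho^{\nu(F')}.
$$
Fix such a $\cG$. By that theorem and the count above, every $u:\{0,1\}^U\to[0,1]$
with $\sum_{|S|>k}\hat u(S)^2\le\kappa$ satisfies
$$
\E[hu^2\mid\cG]=\E[1_Au^2\mid\cG]\le n^{c+o(1)}\beta\,\|u\|^2+n^{C}\kappa ,
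$$
where $C$ depends only on $r$. Take $M>C+(2m+1)(j+2)$. For large $n$ the right
side is then smaller than $\frac\theta8(\|u\|^2+\theta^{2m})$. So no function as in
Lemma~\ref{l.test} exists, and by~\eqref{e.Yh},
$$
\E\bigl[Y_{t/K}(\cM)^{2m}\bigm|\cG\bigr]<\theta^{2m}.
$$
Hence $Y_{t/K}(\cM)>n^{3c}\beta$ has conditional probability at most $n^{-2cm}$.
Since $c$ and $m$ are arbitrary, $Y_{t/K}(\cM)\prec\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.quenched}]
We may assume that $c<1$. Take $\gamma=c/2$. If $\delta_0>\rho^2$, then
$n^c\delta_0>1$ and there is nothing to prove. Otherwise, Proposition~\ref{p.base} and
$\lceil6/\gamma\rceil$ applications of Proposition~\ref{p.step} show that the
procedure is spread at some $t\le n^{-3}$. With probability at least $1/2$, and
independently of $x$, all labels exceed $t$, in which case $\cG_t$ determines $x$.

Apply~\eqref{e.spread} with $W_0=B=\emptyset$ and $F=\{a\}$, where $a\in\cO$. For one of
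the at most two choices of $\sigma$, the $\cM$-run is the true run on $x$. Therefore
$$
\P[a\in J\mid x]\prec\delta_0/\rho=n^{c/2}\delta_0 .
$$
If the symmetrization of the original algorithm asks for the edge $e$, then $e$ or one of
its endpoints belongs to $J$. A union bound over $\cO$ finishes the proof.
\end{proof}

\section{Lower bounds for graph properties}\label{s.lower}

Small revealment does not prevent an algorithm from computing a nontrivial function.
Small quenched revealment does.

\begin{lemma}\label{l.var}
Let $Z\in[-1,1]$ be the output of a randomized algorithm that reads bits of
$x\in\{0,1\}^E$ one at a time, and let $h(x)=\E[Z\mid x]$. Then
$$
\var h\le4(\log n)\,\E[\rev(x)]+n^{-2}.
$$
\end{lemma}

\begin{proof}
Let $U_t\subseteq E$ be an independent random set of density $t$, and let $\cG$ be generated by
$U_t$ and the bits outside $U_t$. Put $g(t)=\sum_S\hat h(S)^2(1-t)^{|S|}$. Then
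$$
-t\,g'(t)=\sum_S\hat h(S)^2\,\P\bigl[|S\cap U_t|=1\bigr]
=\E\sum_{e\in U_t}\E[Z\chi_e\mid\cG]^2 .
$$
Let $I_e$ be the indicator that $e$ is read. For $e\in U_t$ we have
$\E[Z\chi_e\mid\cG]=\E[Z\chi_eI_e\mid\cG]$. Given $\cG$, the variables $\chi_eI_e$,
$e\in U_t$, are orthogonal, as one sees by conditioning on the run just before the later
of two bits is read. Their squared norms are
$\P[I_e=1\mid\cG]\le\E[\rev(x)\mid\cG]$. Bessel's inequality gives
$-t\,g'(t)\le\E[\rev(x)]$. Now $\var h=g(0)-g(1)$. Integrate the last bound over
$[n^{-4},1]$, and use $g(0)-g(n^{-4})\le n^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cov}]
Since $f$ and $\P_p$ are invariant, symmetrizing the algorithm does not change
$\cov(f,Z)$. For the symmetrized algorithm, Theorem~\ref{t.quenched} gives
$\E[\rev(x)]\le n^{-2+o(1)}Q$. So $\var h\le n^{-2+o(1)}Q$ by Lemma~\ref{l.var}. Finally,
$|\cov(f,Z)|=|\cov(f,h)|\le\sqrt{\var f\,\var h}$.
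\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dense}]
Suppose that the statement fails for some $\epsilon$. Taking $a=1/i$, we find
counterexamples with $n=n_i\to\infty$, $q\ge n^{-1/i}$ and $Q<n^{2-\epsilon}$. This
sequence satisfies~\eqref{e.dense}, so $\cov(f,Z)\to0$ by Theorem~\ref{t.cov}, where $Z\in\{0,1\}$ is the output. But
$$
\cov(f,Z)\ge\var f-\tfrac23\,\P[Z\ne f]\ge\tfrac29-\tfrac1{15},
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We may assume that $f$ is increasing. Let $p$ be its critical probability. Repeat an
optimal algorithm $O(\log n)$ times, take the majority, and fix the internal randomness
suitably. This gives a deterministic algorithm which makes at most
$D=O(R(f)\log n)$ queries, $D\le|E|$, and computes a function $g$ with
$\P_p[g\ne f]\le n^{-10}$. Let $a$ be the constant of Theorem~\ref{t.dense} for
$\epsilon=1/2$. If $q\ge n^{-a}$, then $D\ge n^{3/2}$.

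For $q<n^{-a}$ we follow~\cite{OSSS}. Let $\operatorname{Inf}_e(g)$ be the probability that
resampling $x_e$ changes $g$. The main inequality of~\cite{OSSS} gives
$$
\var g\le\sum_e\P[e\text{ is read}]\,\operatorname{Inf}_e(g).
$$
Since $f$ is increasing, $\operatorname{Inf}_e(f)=2\,\E[f\cdot(x_e-p)]$, and by symmetry this
does not depend on $e$. As in~\cite{OS}, the Cauchy--Schwarz inequality gives
$$
\E\Bigl[g\sum_e(x_e-p)\Bigr]=\E\Bigl[g\sum_{e\text{ read}}(x_e-p)\Bigr]\le\sqrt{qD}.
$$
Therefore $\operatorname{Inf}_e(g)\le2\sqrt{qD}/|E|+4n^{-10}$ for every $e$. Since
$\var g\ge1/5$, we get
$$
\tfrac15\le D\bigl(2\sqrt{qD}/|E|+4n^{-10}\bigr),
$$
and so $D=\Omega(n^{4/3}q^{-1/3})=\Omega(n^{4/3+a/3})$. The theorem follows for any
$c<\min\{1/6,a/3\}$.
\end{proof}

\section{Some open questions}\label{s.open}

\begin{enumerate}
\item What happens when $q=n^{-a}$ for a fixed $a\in(0,1)$? Here the neighborhoods of
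about $1/a$ vertices can single out another vertex, so the proof of
Proposition~\ref{p.base} works only for bounded $j$. We do not expect
Theorem~\ref{t.quenched} to hold throughout this range. Is
$R(f)\ge n^{3/2-o(1)}$ for every nonconstant monotone graph property?
\item Can the factor $n^{o(1)}$ in Theorem~\ref{t.cov} be replaced by a power of $\log n$
when $p=1/2$?
\item Do Theorems~\ref{t.cov} and~\ref{t.quenched} extend to uniform hypergraphs? For
which permutation groups acting on the bits do they hold?
\item What is the best dependence on $k$ in Theorem~\ref{t.higher}, and are the
logarithmic factors needed?
\end{enumerate}

\end{document}
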